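\documentclass{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{\Large Particles of the Ising model beyond the Kac-Ward formula, and the McCoy-Wu mass spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the planar Ising model at zero field, the zeros of the Kac-Ward determinant give the energy-momentum relation of a free fermion. We show that a particle structure persists where no such formula is available. Consider the nearest-neighbor ferromagnet on $\Z^d$, $d\ge2$, either in a non-zero field at any temperature, or at zero field above the critical temperature. Below twice the mass gap, the spectrum of its transfer matrix consists of isolated bands of finite multiplicity. These are the zeros of a zeta function built from the free energies of cylinders. No small parameter is needed. As an application we prove the mass formula predicted by McCoy and Wu: at every temperature below the critical one, a weak field $h$ binds the fermions of the planar model into order $1/h$ stable particles, the lightest of which have masses given by the zeros of the Airy function.
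\end{abstract}

\section{Preamble}

The Kac-Ward formula \cite{KW}, which Aizenman and Warzel \cite{AW} derive through a graph zeta function, contains more than the free energy of the planar Ising model. At complex momenta the determinant vanishes along the dispersion relation of a fermion, and the transfer matrix describes a free gas of these particles \cite{Kau,SML}. The formula rests on planarity. In \cite{AW} it is extended to certain crossing interactions with tuned couplings, but it is lost in three dimensions, and also in the plane once a magnetic field is present. Obstructions to closed formulas in these cases are the subject of \cite{LT,Tu,LLQS}. What has long been expected to survive is the description of the model in terms of particles.

This note proves that it does. We i) show that, in any dimension, the spectrum below twice the mass gap is discrete at each momentum, ii) identify it with the zeros of a zeta function which takes over the role of the Kac-Ward determinant, iii) compute it for the planar model in a weak field, throughout the ordered phase.

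Particle structure was established in perturbative regimes by Minlos and Sinai \cite{MS}, Paes-Leme \cite{PL}, Schor \cite{Sch}, and Bricmont and Fr\"ohlich \cite{BF}. Without a small parameter, the closest results are the Ornstein-Zernike theories of Campanino, Ioffe and Velenik \cite{CIV} for $\beta<\beta_c$ and of Ott \cite{Ott} for $h>0$. They isolate the leading pole of the two-point function, by a margin which is not quantified. We know of no earlier non-perturbative result that reaches the two-particle threshold.

The proof compares tori of different sizes. Reading masses off finite-size corrections is familiar from L\"uscher's work \cite{Lus}, and the idea that a bound on the local number of states should force a particle interpretation goes back to \cite{HS,BW}. The step which turns these ideas into a theorem is that the number of eigenvalues in an interval is an integer, and can be recovered from traces which barely depend on the size of the torus.

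We do not treat $h=0$ with $\beta\ge\beta_c$, nor the continuum limit.

\section{The transfer matrix and its spectrum}

On a finite graph a configuration of spins $\sigma_v=\pm1$ has the weight
\[
\exp\Big(\beta\sum_{\{v,v'\}}\sigma_v\sigma_{v'}+h\sum_v\sigma_v\Big),
\]
where the first sum is over the edges and $\beta>0$. We work on $\Z^d$ and assume that
\begin{equation}\label{regime}
h>0,\qquad\text{or}\qquad h=0\ \text{ and }\ \beta<\beta_c .
\end{equation}
The Gibbs state $\langle\cdot\rangle$ is then unique, and its truncated correlations $\langle\cdot\,;\cdot\rangle$ decay exponentially \cite{LP,ABF}. Sites are written $(t,x)\in\Z\times\Z^s$ with $s=d-1$, and $|\cdot|$ is the $\ell^1$ norm.

Let $\Lambda_L=(\Z/L\Z)^s$, and let $T_L$ be the symmetric transfer matrix of the cylinder $\Z\times\Lambda_L$. It is positive definite, has a simple top eigenvalue, and commutes with the shifts $S_y$, $y\in\Lambda_L$. Put $A_L=T_L/\|T_L\|$. For a momentum $p$ in the dual lattice $\Lambda_L^*\subset\T^s=(\mathbb R/2\pi\Z)^s$, list the eigenvalues of $A_L$ on the subspace $\{S_y=e^{ip\cdot y}\}$ as
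\[
\lambda_1(L,p)\ge\lambda_2(L,p)\ge\dots,\qquad \lambda_j(L,p)=e^{-E_j(L,p)} .
\]
Multiplicities are counted, the top eigenvalue $1$ is omitted, and the list is completed by zeros.

Let $F$ be a real local function of the spins in $\{t\le0\}$, and $F^{(n,y)}$ its image under $(t,x)\mapsto(n-t,x+y)$. On the cylinder the covariance of the two is a diagonal matrix element of $A_L^nS_y$. Letting $L\to\infty$ gives a positive measure $\nu_F$ on $[0,1]\times\T^s$ with
\begin{equation}\label{spec}
\langle F;F^{(n,y)}\rangle=\int\lambda^ne^{ip\cdot y}\,d\nu_F(\lambda,p),\qquad n\ge0 .
\end{equation}
The closure $\Sigma$ of the union of the supports of these measures is the infinite-volume excitation spectrum. The \emph{mass gap} is
\[
m=-\lim_{n\to\infty}\tfrac1n\log\langle\sigma_0;\sigma_{(n,0)}\rangle\in(0,\infty).
\]
By the FKG inequality, the covariance of two local functions is bounded by a multiple of the sum of the spin covariances between their supports \cite{Leb}. Hence $\lambda\le e^{-m}$ on $\Sigma$.

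For $d=2$ and $h=0$ the Fourier transform of the Kac-Ward determinant is proportional to $Y+Y^{-1}-\cos k_1-\cos k_2$, where $Y=\sinh2\beta$. As a function of $u=e^{ik_1}$ it vanishes at $u=e^{\pm\gamma(k_2)}$, with
\begin{equation}\label{gamma}
\cosh\gamma(k)=Y+Y^{-1}-\cos k,\qquad\gamma(k)\geq0 .
\end{equation}
This is the energy of Kaufman's fermion \cite{Kau}.

To define a substitute for the determinant, let $\psi(\Gamma)$ be the pressure per site of the quotient graph $\Z^d/\Gamma$, for a subgroup $\Gamma\subset\Z^d$. For infinite quotients it is defined as a limit, see Lemma~\ref{lem:loc}. The contribution of clusters that wind around a cylinder is
\[
g(v)=\psi(\Z v)-\psi(\{0\}),\qquad v=(n,y)\in\Z^d .
\]
In analogy with $\det(1-u\mathcal M)=\exp(-\sum_nu^n\tr\mathcal M^n/n)$ we set, for small $|u|$,
\begin{equation}\label{zeta}
\zeta(u,p)^{-1}=\exp\Big(-\sum_{n\ge n_0}\ \sum_{y\in\Z^s}g(n,y)\,u^ne^{-ip\cdot y}\Big).
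\end{equation}
Here $n_0$ is the constant of Lemma~\ref{lem:loc}. Increasing it does not affect the zeros.

\begin{theorem}[Particle structure]\label{thm:main}
Let $d\ge2$ and assume \eqref{regime}. There are continuous functions $E_1\le E_2\le\dots$ from $\T^s$ to $[m,2m]$, with $E_1(0)=m$, such that the following hold.
\begin{enumerate}
\item For each $E<2m$, only finitely many of the $E_j$ take a value below $E$, and
\[
\max_j\ \max_{p\in\Lambda_L^*}\big|E_j(L,p)\wedge E-E_j(p)\wedge E\big|=O(L^{-1/12}).
\]
\item In the region $\lambda>e^{-2m}$ the spectrum $\Sigma$ is contained in the union of the bands $\lambda=e^{-E_j(p)}$. For $h>0$ it is equal to this union. For every $p$ and $E<2m$,
\begin{equation}\label{twopoint}
\sum_ye^{-ip\cdot y}\langle\sigma_0;\sigma_{(n,y)}\rangle=\sum_{j:\,E_j(p)\le E}w_j(p)\,e^{-nE_j(p)}+O(e^{-nE}),\qquad w_j(p)\ge0 .
\end{equation}
\item The function $\zeta(u,p)^{-1}$ extends to a jointly analytic function on a complex neighborhood of $\{|u|<e^{2m}\}\times\T^s$. For real $p$ its zeros in this disc are exactly the points $u=e^{E_j(p)}$ with $E_j(p)<2m$, with multiplicity.
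\end{enumerate}
\end{theorem}

By the last item, the bands are real analytic wherever they are simple. The restriction \eqref{regime} cannot simply be dropped: for $d=2$, $h=0$ and $\beta>\beta_c$, a continuum of two-fermion states starts at $m$. Section~\ref{sec:mesons} describes what a field does to that continuum.

\section{Traces and winding clusters}

\subsection{Locality of the pressure}

\begin{lemma}\label{lem:loc}
There are $n_0,\kappa,C_0>0$ with the following property. If two subgroups $\Gamma,\Gamma'$ of finite index contain the same vectors of norm at most $R$, and no non-zero vector of norm below $n_0$, then
\[
|\psi(\Gamma)-\psi(\Gamma')|\le C_0e^{-\kappa R}.
\]
For $h>0$ one may take $n_0=3$, $\kappa=h\wedge1$ and $C_0=C/\kappa$, with $C$ a numerical constant.
\end{lemma}

For a subgroup $\Gamma$ of infinite index we can therefore define $\psi(\Gamma)$ as the limit along finite-index subgroups that agree with $\Gamma$ on growing balls. The lemma remains valid for these. In particular $|g(v)|\le C_0e^{-\kappa(|v|-1)}$.

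\begin{proof}
The balls of radius $k$ in the two quotient graphs are isomorphic when $2k+1\le R$.

Let $h>0$. The argument follows \cite{LP}. For a $2d$-regular graph $G$ on $N$ vertices, the partition function equals $e^{(\beta d+h)N}P_G(z)$, where $z=e^{-2h}$ and
\[
P_G(z)=\sum_{X\subset G}(ze^{-4d\beta})^{|X|}e^{4\beta e(X)} .
\]
Here $e(X)$ is the number of edges within the vertex set $X$. By the Lee-Yang theorem \cite{LY} the zeros of $P_G$ lie on the unit circle. Thus
\begin{equation}\label{mayer}
\log P_G(z)=\sum_{k\ge1}a_k(G)z^k,\qquad|a_k(G)|\le N/k .
\end{equation}
By the Mayer expansion, $a_k(G)$ is a sum over the connected sets $X$ with $|X|\le k$ of terms that depend only on the subgraph induced on $X$. Sharing each term equally among the vertices of $X$, we get $a_k(G)=\sum_v\alpha_k(v)$, where $\alpha_k(v)$ depends only on the ball of radius $k$ about $v$. On $\Z^d/\Gamma$ this is a constant $\alpha_k(\Gamma)$, of modulus at most $1/k$, and
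\[
\psi(\Gamma)=\beta d+h+\sum_k\alpha_k(\Gamma)z^k .
\]
The terms with $2k+1\le R$ are the same for $\Gamma$ and $\Gamma'$, which proves the claim.

Let $h=0$. By \eqref{spec} and lattice symmetry, $\langle\sigma_0\sigma_v\rangle\le e^{-mr}$ on the boundary of the box $[-r,r]^d$. So for any $\varepsilon\in(0,m)$ and large $r$,
\begin{equation}\label{simon}
\sum_{\|v\|_\infty=r}\langle\sigma_0\sigma_v\rangle\le e^{-(m-\varepsilon/2)r}.
\end{equation}
Fix one such $r$, and take $n_0$ so large that this box embeds in the quotient graphs. Iterating the Simon-Lieb inequality \cite{Sim,Lieb} shows that the magnetization at the center of a ball with plus boundary condition is exponentially small in the radius. This holds uniformly over the quotients and over the inverse temperatures in $[0,\beta]$. By the monotone coupling, the same is true of the influence of any boundary condition on the energy density at the center. Integrating in the inverse temperature gives the claim.
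\end{proof}

\subsection{Traces as partition functions of tori}

For the rest of this section fix $\mu\in(0,m]$ and $\varepsilon\in(0,\mu/10)$. Let $B\ge2$ be the least integer with $\kappa(B-1)\ge4\mu$. All statements are for $n\ge n_*$, where $n_*>2B$ is sufficiently large. For Section~\ref{sec:mesons} we record that, when $h>0$, each requirement made below is met by
\begin{equation}\label{nstar}
n_*=C\kappa^{-2},\qquad C=C(d,\mu,\varepsilon).
\end{equation}

\begin{lemma}\label{lem:torus}
For $L\ge n^4$ and $y\in\Lambda_L$,
\[
\log\tr(A_L^nS_y)=nL^s\big[g(v)+O(C_0e^{-\kappa Bn})\big].
\]
If $y$ has a representative with $|y|\le(B-1)n$, then $v=(n,y)$. Otherwise either the first coordinate of $v$ is at least $2n$, or the term $g(v)$ is absent.
\end{lemma}

\begin{proof}
Let $\Gamma_0=\{0\}\times L\Z^s$ and $\Gamma=\Z(n,y)+\Gamma_0$. The trace of $T_L^nS_y$ is the partition function of $\Z^d/\Gamma$, and $\log\|T_L\|=L^s\psi(\Gamma_0)$. Therefore
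\begin{equation}\label{exact}
\log\tr(A_L^nS_y)=nL^s\,[\psi(\Gamma)-\psi(\Gamma_0)] .
\end{equation}
Suppose that $v_1,v_2\in\Gamma$ are non-zero and have norm at most $R=Bn$. Their first coordinates are $j_1n$ and $j_2n$, with $j_1,j_2\ne0$ because $L>R$. The vector $j_2v_1-j_1v_2$ lies in $\Gamma_0$ and has norm at most $2R^2<L$, so it vanishes. Thus the vectors of $\Gamma$ of norm at most $R$ are multiples of one primitive vector $v\in\Gamma$, or there are no non-zero ones. Now apply Lemma~\ref{lem:loc} to compare $\Gamma$ with $\Z v$ (or with $\{0\}$), and $\Gamma_0$ with $\{0\}$.
\end{proof}

\subsection{The decay of the winding weights}

Lemma~\ref{lem:loc} gives a crude decay rate for $g$. The correct rate is the mass gap.

\begin{lemma}\label{lem:decay}
For $n\ge n_*$ and all $y$, we have $|g(n,y)|\le e^{-(\mu-\varepsilon)n}$.
\end{lemma}

\begin{proof}
For $|y|>(B-1)n$ this follows from Lemma~\ref{lem:loc}. Assume $|y|\le(B-1)n$.

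\emph{The case $h=0$.} Take $L=n^4$. By \eqref{simon} and the Simon-Lieb inequality, the two-point function on $\Z\times\Lambda_L$ decays along the cylinder at rate at least $m-\varepsilon/2$. By the FKG bound all covariances do. Hence $\lambda_1(L,p)\le e^{-(m-\varepsilon/2)}$ for all $p$. For $n_1=\lceil C\log n\rceil$, equation \eqref{exact} and Lemma~\ref{lem:loc} give $\tr A_L^{n_1}-1\le1$. Consequently
\[
|\tr(A_L^nS_y)-1|\le\tr A_L^n-1\le e^{-(m-\varepsilon/2)(n-n_1)},
\]
and Lemma~\ref{lem:torus} completes this case.

\emph{The case $h>0$.} Here we realize a piece of the cylinder $\Z^d/\Z(n,y)$ by a local surgery on $\Z^d$. The argument applies to all $|y|\le n^2$. Let $n^4\le\ell\le n^5$, and let $W\subset\Z^s$ be a box whose sides $\ell_1,\dots,\ell_s$ belong to $\{\ell,\ell+1\}$. For each $x\in W$,
\begin{itemize}
\item remove the edges $(0,x)\sim(1,x)$ and $(n,x+y)\sim(n+1,x+y)$,
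\item insert the edges $(0,x)\sim(n+1,x+y)$ and $(1,x)\sim(n,x+y)$.
\end{itemize}
The new graph is again $2d$-regular. Let $\Xi(W,n,y)$ be the factor by which the surgery multiplies the partition function of a large torus, in the infinite-volume limit. It is the Gibbs expectation of a local function.

Expand $e^{\beta\sigma\sigma'}=\cosh\beta+\sigma\sigma'\sinh\beta$ on the inserted edges. This writes $\Xi$ as a sum, with positive coefficients, of expectations of a function of the layers $0,1$ times its image under $(t,x)\mapsto(n+1-t,x+y)$. Neither the functions nor the coefficients depend on $(n,y)$. By \eqref{spec},
\begin{equation}\label{window}
\Xi(W,n,y)=\Xi(W)\Big[1+\int\lambda^{n-1}e^{ip\cdot y}\,d\nu_W\Big],
\end{equation}
where $\Xi(W)=\lim_{n\to\infty}\Xi(W,n,y)>0$, and $\nu_W$ is a positive measure supported in $\Sigma$.

On the other hand, \eqref{mayer} gives $\log\Xi(W,n,y)=\sum_kb_k(W,n,y)z^k$. The coefficient $b_k$ is the change of $a_k$ under the surgery. It can be computed on a torus of side $C(k+n+\ell+|y|)$, so
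\[
|b_k(W,n,y)|\le C(k+n+\ell+|y|)^d .
\]
For $n\ge2k+2$ it does not depend on $(n,y)$. Call its value then $b_k(W)$, so that $\log\Xi(W)=\sum_kb_k(W)z^k$. We apply this with $(n_1,0)$ in place of $(n,y)$, where $n_1=\lceil C\kappa^{-1}\log n\rceil$. Only the terms with $2k+2>n_1$ contribute to $\log\Xi(W,n_1,0)-\log\Xi(W)$, and their sum is small. It follows that
\begin{equation}\label{windowbound}
\int\lambda^{n_1-1}d\nu_W\le1,\qquad\text{and hence}\qquad\int\lambda^{n-1}d\nu_W\le e^{-\mu(n-n_1)} .
\end{equation}

It remains to extract the bulk term. Let $\Delta$ be the mixed difference with respect to $\ell_1,\dots,\ell_s$, an alternating sum over $2^s$ boxes. The ball of radius $k$ about $(t,x)$ in the new graph depends on $W$ only through the pattern $(W-x)\cap[-k',k']^s$, where $k'=(k+1)(|y|+1)$. If $2k'+1\le\ell$, lengthening a side of $W$ by one adds exactly one value of the corresponding coordinate of $x$ for which the pattern is full in that direction. Thus $\Delta b_k$ is the contribution of a single column $\{(t,x):t\in\Z\}$ with full pattern. In that column the $n$ vertices with $1\le t\le n$ have the balls of $\Z^d/\Z(n,y)$, and the others have the balls of $\Z^d$. Therefore
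\[
\Delta b_k(W,n,y)=n\,[\alpha_k(\Z(n,y))-\alpha_k(\{0\})],\qquad\Delta b_k(W)=0 .
\]
The remaining terms have $k\ge n^2/3$, and they contribute $O(e^{-3\mu n})$. Combining this with \eqref{window} and \eqref{windowbound}, and expanding the logarithm, we find
\begin{equation}\label{bulk}
n\,g(n,y)=\Delta\int\lambda^{n-1}e^{ip\cdot y}\,d\nu_W+O(e^{-2(\mu-\varepsilon)n}).
\end{equation}
Since $\mu n_1\le\varepsilon n/2$, the claim follows from \eqref{windowbound}.
\end{proof}

We arrive at an approximate trace formula whose right side does not involve $L$. Put
\[
\theta_n(p)=n\sum_{|y|\le(B-1)n}g(n,y)e^{-ip\cdot y},\qquad\rho=e^{-(2\mu-5\varepsilon)},\qquad\eta=\frac{\varepsilon}{2s}.
\]

\begin{proposition}\label{prop:trace}
If $n\ge n_*$ and $n^4\le L\le e^{\eta n}$, then for all $p\in\Lambda_L^*$
\[
\sum_j\lambda_j(L,p)^n\le e^{-(\mu-3\varepsilon)n}\qquad\text{and}\qquad\Big|\sum_j\lambda_j(L,p)^n-\theta_n(p)\Big|\le\rho^n .
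\]
\end{proposition}

\begin{proof}
We have $nL^s\le e^{\varepsilon n}$. Exponentiating the formula of Lemma~\ref{lem:torus} and using Lemma~\ref{lem:decay} gives
\[
\tr(A_L^nS_y)-1=nL^sg(n,y)\,\mathbf 1[\,|y|\le(B-1)n\,]+O(e^{-(2\mu-4\varepsilon)n}).
\]
The case $y=0$ implies the first claim. For the second, multiply by $L^{-s}e^{-ip\cdot y}$ and sum over $y\in\Lambda_L$.
\end{proof}

\section{From traces to bands}

Fix $\rho_1\in(\rho,1)$. Unless stated otherwise, the constants $c,C$ in this section depend only on $d,\mu,\varepsilon,\rho_1$. Theorem~\ref{thm:main} is obtained by taking $\mu=m$ and letting $\varepsilon\downarrow0$ and $\rho_1\downarrow e^{-2m}$.

\subsection{Counting eigenvalues with polynomials}

We need a polynomial which is close to a step function on $[0,1]$ and whose coefficients do not amplify the error $\rho^n$. The usual majority-vote construction provides one. Choose an integer $r$ with $(\rho/\rho_1)^r\le e^{-3}$. For $x\in[\rho_1,1]$ let
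\[
Q_{k,x}(\lambda)=\sum_{i\ge kx^r}\binom ki\lambda^{ri}(1-\lambda^r)^{k-i}=\sum_nq_n\lambda^n .
\]

\begin{lemma}\label{lem:poly}
The coefficients $q_n$ vanish unless $ck\le n\le rk$, and $\sum_n|q_n|\rho^n\le2e^{-ck}$. On $[0,1]$ we have $0\le Q_{k,x}\le1$, and
\[
\big|Q_{k,x}(\lambda)-\mathbf 1[\lambda\ge x]\big|\le e^{-ck(\lambda-x)^2}.
\]
\end{lemma}

\begin{proof}
Put $w=x^r\ge\rho_1^r$ and $w_0=\rho^r\le e^{-3}w$. Then
\[
\sum_n|q_n|\rho^n\le\sum_{i\ge wk}\binom kiw_0^i(1+w_0)^{k-i}\le e^{kw_0}\sum_{i\ge wk}(ew_0/w)^i\le2e^{-wk}.
\]
The value $Q_{k,x}(\lambda)$ is the probability that a binomial variable with parameters $k$ and $\lambda^r$ is at least $wk$. The last claim is thus Hoeffding's inequality.
\end{proof}

Let $n(L)=\max\{n_*,\lceil\eta^{-1}\log L\rceil\}$ and $N(L)=\rho^{-n(L)}$, and define the trigonometric polynomial
\[
\Theta_{k,x}(p)=\sum_nq_n\theta_n(p).
\]
Assume that $L\ge(rk)^4$ and $n(L)\le ck$. Proposition~\ref{prop:trace} then applies to $n(L)$ and to every exponent that occurs in $Q_{k,x}$. For $p\in\Lambda_L^*$ it gives
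\begin{equation}\label{count}
\sum_j\lambda_j(L,p)^{n(L)}\le1,\qquad\Big|\sum_jQ_{k,x}(\lambda_j(L,p))-\Theta_{k,x}(p)\Big|\le2e^{-ck}.
\end{equation}
By the first bound, at most $N(L)$ eigenvalues exceed $\rho$. The others contribute at most $2N(L)e^{-ck}$ to the second sum, because
\begin{equation}\label{small}
Q_{k,x}(\lambda)\le2e^{-ck}(\lambda/\rho)^{n(L)}\qquad\text{for }\lambda\le\rho .
\end{equation}
Hence for $0<\delta<1$, up to errors $O(N(L)e^{-ck\delta^2})$,
\begin{equation}\label{sandwich}
\#\{j:\lambda_j(L,p)\ge x+\delta\}\ \le\ \Theta_{k,x}(p)\ \le\ \#\{j:\lambda_j(L,p)>x-\delta\}.
\end{equation}

We shall also use the following \emph{sampling bound}. The Fourier coefficients of a trigonometric polynomial of degree less than $L/2$ are bounded by its maximal modulus on $\Lambda_L^*$. So its supremum and its Lipschitz constant exceed that maximum by at most a power of the degree. Taking $L=(rk)^4$ shows that $\Theta_{k,x}$ has Lipschitz constant at most $C_*k^C$, where $C_*$ may depend on $n_*$.

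\subsection{Convergence of the eigenvalues}

Let $k\ge Cn_*^4$, and call $L$ \emph{adapted} to $k$ if $(rk)^4\le L\le\exp(k^{1/4})$. Then $N(L)\le\exp(Ck^{1/4})$. With $\delta=k^{-1/3}$, the errors in \eqref{sandwich} are less than $1/10$.

Suppose that $L,L'$ are both adapted to $k$, and that $p\in\Lambda_L^*$ and $p'\in\Lambda_{L'}^*$ satisfy $C_*k^C|p-p'|\le1/2$. The counting functions are integers, so \eqref{sandwich} gives
\[
\#\{j:\lambda_j(L',p')\ge x+\delta\}\le\#\{j:\lambda_j(L,p)>x-\delta\}\qquad\text{for all }x\in[\rho_1,1],
\]
and likewise with the two pairs exchanged. Consequently, for every $j$,
\begin{equation}\label{cauchy}
\big|\lambda_j(L,p)\vee\rho_1-\lambda_j(L',p')\vee\rho_1\big|\le2k^{-1/3}.
\end{equation}

For $p\in\T^s$ let $L_k=\lfloor\exp(k^{1/4})\rfloor$, and let $p_k$ be a point of $\Lambda_{L_k}^*$ nearest to $p$. For large $k$, the size $L_k$ is adapted to every $k'\in[k,2k]$, and $|p-p_k|$ is smaller than any power of $1/k$. By \eqref{cauchy} and a dyadic summation, $\lambda_j(L_k,p_k)\vee\rho_1$ converges to a limit $\lambda_j(p)$. The error is $O(k^{-1/3})$, uniformly in $j$ and $p$. Three consequences follow.
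\begin{itemize}
\item Applied to two nearby momenta, \eqref{cauchy} shows that $\lambda_j$ is continuous.
\item The matrix $A_{L_k}$ is finite. So for all but finitely many $j$ we have $\sup_p\lambda_j(p)\le\rho_1+O(k^{-1/3})$, and here $k$ is arbitrary.
\item Any large $L$ is adapted to $k=\lfloor L^{1/4}/r\rfloor$. So $\lambda_j(L,p)\vee\rho_1=\lambda_j(p)+O(L^{-1/12})$, uniformly in $j$ and $p\in\Lambda_L^*$.
\end{itemize}
The limits obtained for different $\rho_1$ are truncations of one another. They define continuous functions $e^{-E_j(p)}\ge e^{-2m}$, and item 1 of Theorem~\ref{thm:main} is proved. The first bound of Proposition~\ref{prop:trace} shows that $E_j\ge m$.

At $p=0$ the Lipschitz estimate is not needed, since $p_k=0$. We thus have the explicit version
\begin{equation}\label{explicit}
\big|\lambda_j(L,0)\vee\rho_1-e^{-E_j(0)}\vee\rho_1\big|\le CL^{-1/12}\qquad\text{for all }L\ge Cn_*^{16},
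\end{equation}
valid for any choice of $\mu\le m$.

\subsection{The infinite-volume spectrum}

Each $\nu_F$ is a weak limit of measures carried by the points $(\lambda_j(L,p),p)$. By item 1, its support in $\{\lambda>e^{-2m}\}$ lies on the bands.

For $F=\sigma_0$ the covariances \eqref{spec} are summable in $y$. Hence $d\nu_F=d\nu_p(\lambda)\,dp/(2\pi)^s$, where $\nu_p$ depends weakly continuously on $p$ and has the left side of \eqref{twopoint} as its moments. By continuity, for every $p$ the measure $\nu_p$ is carried by $[0,e^{-2m}]$ and the points $e^{-E_j(p)}$. This gives \eqref{twopoint}. At $p=0$ the sum in \eqref{twopoint} is at least $\langle\sigma_0;\sigma_{(n,0)}\rangle$, so $E_1(0)=m$.

Now let $h>0$, and suppose that a point $(\lambda_0,p_0)$ of a band, with $\lambda_0>\rho_1$, is not in $\Sigma$. Choose a small $\delta>0$ such that $\Sigma$ avoids the $2\delta$-neighborhood of this point, in the supremum norm. From here on the constants may depend on all the parameters. Put
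\[
Q=Q_{k,\lambda_0-\delta}-Q_{k,\lambda_0+\delta}=\sum_nq_n\lambda^n,\qquad
\varphi(p)=\prod_{i=1}^s\Big(\frac{1+\cos(p-p_0)_i}2\Big)^k=\sum_y\hat\varphi(y)e^{ip\cdot y}.
\]
Both functions are non-negative, and $\sum_y|\hat\varphi(y)|=1$. We evaluate
\[
I_k=\sum_{n,y}q_n\,\hat\varphi(y)\,n\,g(n,y)
\]
in two ways, with $L=\ell=(rk)^4$.

By \eqref{count}, $I_k$ is within $O(e^{-ck})$ of the average of $\varphi(p)\sum_jQ(\lambda_j(L,p))$ over $\Lambda_L^*$. For $p$ near $p_0$ the last sum is at least $1/2$. Hence $I_k\ge ck^{-s/2}$.

By \eqref{bulk}, $I_k$ is within $O(e^{-ck})$ of $\Delta\int\lambda^{-1}Q(\lambda)\varphi(p)\,d\nu_W$. On $\Sigma$ the integrand is at most $Ce^{-ck}(\lambda/\rho)^{n_1-1}$, by Lemma~\ref{lem:poly} and the argument for \eqref{small}. Here $n_1=O(\log k)$ is the exponent in \eqref{windowbound}. So $I_k$ is exponentially small. This contradiction completes the proof of item 2.

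\subsection{The zeta function}

Fix $p_0$. Choose $x\in(\rho_1,1)$ and a small $\delta>0$ so that, for $p$ in a neighborhood $U$ of $p_0$, no $\lambda_j(p)$ is within $2\delta$ of $x$. Let $J$ be the number of those above $x$. We claim that, uniformly for $p$ near $p_0$,
\begin{equation}\label{theta}
\theta_n(p)=\sum_{j\le J}\lambda_j(p)^n+O\big((x+2\delta)^n\big).
\end{equation}
For $k\ge n$ let $P_k=\sum_iq_i\theta_{n+i}$, where the $q_i$ are the coefficients of $Q_{k,x}$. As in \eqref{count},
\[
P_k(p)=\sum_j\lambda_j(L,p)^nQ_{k,x}(\lambda_j(L,p))+O(e^{-ck})\qquad\text{on }\Lambda_L^*,
\]
provided that $L\ge((r+1)k)^4$ and $n(L)\le ck$. By the sampling bound, the Lipschitz constant of $P_k$ is at most a power of $k$.

First take $L=\lfloor e^{c'k}\rfloor$, with $c'$ so small that $N(L)e^{-ck\delta^2}$ is exponentially small. On $U\cap\Lambda_L^*$ both $P_k$ and $P_{k+1}$ are then exponentially close to $\sum_{j\le J}\lambda_j(L,p)^n$. By the Lipschitz bound, $P_{k+1}-P_k$ is exponentially small in $k$ for all $p$ near $p_0$, and $P_k(p)\to\sum_{j\le J}\lambda_j(p)^n$. For $k=Kn$, with $K$ a large constant, this gives
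\[
P_k(p)=\sum_{j\le J}\lambda_j(p)^n+O(x^n).
\]
Next keep $k=Kn$ and take $L=((r+1)k)^4$. On all of $\Lambda_L^*$,
\[
\theta_n(p)-P_k(p)=\sum_j\lambda_j(L,p)^n\big[1-Q_{k,x}(\lambda_j(L,p))\big]+O(\rho^n).
\]
The eigenvalues below $x+\delta$ contribute at most $(x+\delta)^{n-n(L)}$, where $n(L)=O(\log n)$. The others contribute $O(x^n)$ if $K$ is large. The sampling bound extends this estimate to all $p$, at the cost of a power of $n$. This proves \eqref{theta}.

Let $D(u,p)=\exp(-\sum_{n\ge n_*}\theta_n(p)u^n/n)$. By \eqref{theta}, it equals $\prod_{j\le J}(1-u\lambda_j(p))$ times a function that is holomorphic and free of zeros in $|u|<(x+2\delta)^{-1}$. By compactness of $\T^s$, it is bounded on $\{|u|\le u_0\}\times\T^s$ for any $u_0<1/\rho_1$. Its $n$-th Taylor coefficient is therefore $O(u_0^{-n})$ for real $p$. This coefficient is a trigonometric polynomial of degree at most $Bn$, so for complex $p$ it is $O(u_0^{-n}e^{Bn|\operatorname{Im}p|})$. Hence $D$ is jointly analytic.

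Finally, $D$ and $\zeta^{-1}$ differ only through the terms with $n<n_*$ or $|y|>(B-1)n$. Since $|g(v)|\le Ce^{-\kappa|v|}$ and $\kappa B\ge4m$, these form an analytic factor without zeros near $\{|u|<e^{2m}\}\times\T^s$. This proves item 3, and with it Theorem~\ref{thm:main}.\qed

\section{Confinement of the planar fermions}\label{sec:mesons}

Let $d=2$ and $\beta>\beta_c$. Write $\tau=\gamma(0)>0$ for the mass of the fermion \eqref{gamma}, and $m^*$ for the spontaneous magnetization. Let $-\xi_1>-\xi_2>\dots$ be the zeros of the Airy function.

\begin{theorem}[The McCoy-Wu spectrum]\label{thm:mesons}
As $h\downarrow0$, the masses of Theorem~\ref{thm:main} satisfy, for each fixed $j$,
\begin{equation}\label{airy}
E_j(0)=2\tau+\xi_j\,\frac{(2m^*h)^{2/3}}{(\sinh\tau)^{1/3}}+o(h^{2/3}).
\end{equation}
Moreover, for each $E<4\tau$,
\begin{equation}\label{weyl}
\lim_{h\downarrow0}\ h\cdot\#\{j:E_j(0)\le E\}=\frac1{4\pi m^*}\int_{-\pi}^{\pi}\big(E-2\gamma(k)\big)_+\,dk .
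\end{equation}
\end{theorem}

The case $j=1$ is the inverse correlation length. By Theorem~\ref{thm:main}, each of these masses lies on an isolated band of the infinite-volume spectrum, and they are the only exponents that can occur in \eqref{twopoint} at $p=0$. We do not compute the weights $w_j$.

The break-up of the two-fermion continuum into these levels was predicted by McCoy and Wu \cite{MW}, in the scaling limit. Formal expansions were developed by Fonseca and Zamolodchikov \cite{FZ} and, for the quantum chain, by Rutkevich \cite{Rut}. The picture of two domain walls joined by a linear potential is taken from these works. A related rigorous appearance of the Airy operator, for a single interface pressed against a wall, is in \cite{IOSV}. The difficulty is that the field is not a small perturbation of the infinite system. Estimate \eqref{explicit} removes it, by reducing the problem to a ring whose length is a fixed power of $1/h$.

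\subsection{A normal form on a ring}

Let $Z_j$ be the spin at $j\in\Z/L\Z$, and let $|\pm\rangle$ be the two constant configurations. A \emph{kink} is a bond with $Z_jZ_{j+1}=-1$. We write $\cN$ for the number of kinks and $\cN_-$ for the number of minus spins. Set
\[
H_0=\sum_j\sum_{i\in\Z}\hat\gamma(i)\,c^\dagger_{j+i}c_j ,
\]
where $\hat\gamma$ denotes the Fourier coefficients of $\gamma$, and the $c_j$ are the Jordan-Wigner fermions of the kinks. Thus $c^\dagger_{j+i}c_j$ moves a kink by $i$ steps to a vacant bond, by flipping the spins it passes, with a sign $-1$ for each kink that it passes. The operator $H_0$ commutes with $\cN$, and $H_0\ge\tau\cN$.

An \emph{extensive observable} is a sum $O=\sum_jO_j$ of the translates of a bounded operator $O_0$. We say that $O$ is of class $\cE$ if, for every $b$, the operator $O_0$ is within $Ce^{-cb}$ in norm of an operator acting on $[-b,b]$. It is of class $\cS$ if the error decays faster than any power of $b$. All constants are required to be independent of $L$ and $h$.

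\begin{proposition}\label{prop:normal}
Let $L=\lceil h^{-36}\rceil$. There is a self-adjoint $V=\sum_jV_j$ of class $\cS$ with
\[
\|V_j|+\rangle\|=O(h^\infty),\qquad\langle-|V_j|-\rangle=2m^*+o(1),
\]
such that at zero momentum the ordered eigenvalues of $-\log T_L$ and of $H_0+hV$ differ by a common constant, up to $O(h^2)$.
\end{proposition}

Here $O(h^\infty)$ means smaller than any power of $h$. The proof is a perturbative calculation to a fixed finite order, and is given in the Appendix.

\subsection{Proof of Theorem~\ref{thm:mesons}}

\emph{Reduction to the ring.} By the GHS inequality \cite{GHS}, the truncated two-point function at $h>0$ is bounded by that of the plus state at $h=0$. The latter decays along the axis at rate $2\tau$ \cite{Wu}. So $m\ge2\tau$, and we may take $\mu=2\tau$ for all $h$. Given $E<4\tau$, fix $\varepsilon$ and $\rho_1$ with $\rho<\rho_1<e^{-E}$. By \eqref{nstar}, the size $L=\lceil h^{-36}\rceil$ is allowed in \eqref{explicit} when $h$ is small, and the error there is $O(h^3)$. It therefore suffices to prove \eqref{airy} and \eqref{weyl} for the zero-momentum excitation energies of $H_0+hV$.

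\emph{Comparison with a linear potential.} Let $b=\lceil h^{-1/10}\rceil$. Replacing $V_j$ by a self-adjoint operator acting on the block $[j-b,j+b]$ costs $O(h^\infty)$. Let $P_j^\pm$ be the projections on the configurations that are identically $\pm1$ on this block, and put $P_j^0=1-P_j^+-P_j^-$. After the replacement,
\[
V_jP_j^+=O(h^\infty),\qquad P_j^-V_jP_j^-=(2m^*+o(1))P_j^- .
\]
The Cauchy-Schwarz inequality bounds the cross terms between $P_j^-$ and $P_j^0$ by $C(b^{-1}P_j^-+bP_j^0)$. Hence
\[
\pm(V_j-2m^*P_j^-)\le o(1)P_j^-+CbP_j^0+O(h^\infty).
\]
A block which is not constant contains a kink, so
\[
\sum_jP_j^0\le2b\,\cN,\qquad0\le\cN_--\sum_jP_j^-\le2b\,\cN .
\]
Summing over $j$, we obtain $H^--O(h^\infty)\le H_0+hV\le H^++O(h^\infty)$, where
\[
H^\pm=H_0\pm Ch^{4/5}\cN+a_\pm h\,\cN_-,\qquad a_\pm=2m^*+o(1).
\]
By the min-max principle it is enough to treat $H^\pm$. These operators conserve $\cN$.

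\emph{The sectors.} For $\cN=0$ the state $|+\rangle$ has energy $0$, and $|-\rangle$ has energy $a_\pm hL\to\infty$. For $\cN\ge4$ the energy is at least $4\tau-o(1)$. For $\cN=2$, the zero-momentum states are functions of the length $x\in\{1,\dots,L-1\}$ of the minus interval. Because of the fermionic sign, $H_0$ acts on their odd $2L$-periodic extensions as convolution with $2\hat\gamma$. Up to an additive constant of order $h^{4/5}=o(h^{2/3})$, we are left with the operator
\[
\mathfrak h=2\gamma(-i\nabla)+a_\pm h\,|x|\qquad\text{on odd functions on }\Z/2L\Z .
\]

\emph{The low-lying levels.} By \eqref{gamma}, $2\gamma(k)-2\tau=k^2/\sinh\tau+O(k^4)$, and this function is at least $ck^2$ on $[-\pi,\pi]$. Rescale $x$ by $h^{1/3}$ and interpolate linearly. The quadratic form of $h^{-2/3}(\mathfrak h-2\tau)$ then dominates $c\int(|f'|^2+|x||f|^2)$. So normalized functions of bounded energy form a precompact family in $L^2$. Along convergent sequences, Fatou's lemma in position and in Fourier space bounds the limit of the forms from below by the form of
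\[
-\frac1{\sinh\tau}\frac{d^2}{dx^2}+2m^*|x|\qquad\text{on odd functions in }L^2(\mathbb R).
\]
On smooth compactly supported odd functions the forms converge to this one. By the min-max principle the eigenvalues converge as well. The eigenvalues of the limit are $\xi_j(2m^*)^{2/3}(\sinh\tau)^{-1/3}$, which proves \eqref{airy}.

\emph{The counting function.} Truncate $\hat\gamma$ at a large fixed range, which changes $\mathfrak h$ by little in norm. Cut the region $1\le x\le C/h$ into intervals of a large fixed length $\ell$, and decouple them from each other and from the rest. This is a perturbation of rank $O(1/(h\ell))$. For large $C$ the rest has no spectrum below $E$. On each interval the potential is constant up to $O(h\ell)$, and Szeg\H o's theorem on the eigenvalue distribution of Toeplitz matrices applies. Let $h\to0$, then $\ell\to\infty$, and then remove the truncation. We find that $h$ times the number of eigenvalues below $E$ converges to
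\[
\frac1{2\pi}\,\big|\{(x,k)\in(0,\infty)\times[-\pi,\pi]:\ 2\gamma(k)+2m^*x\le E\}\big| .
\]
This is the right side of \eqref{weyl}. It is continuous in $E$, so the $o(1)$ shifts made above do not affect the limit.\qed

\appendix
\section{Proof of the normal form}

\subsection*{Tools}

We use the following consequences of the Lieb-Robinson bounds \cite{BMNS,NSY}. Let $H\in\cE$ be self-adjoint, and for a function $f$ write
\[
f_H(O)=\int f(t)\,e^{itH}Oe^{-itH}dt .
\]
In an eigenbasis of $H$, this multiplies the matrix elements of $O$ by $\hat f(\omega)=\int f(t)e^{i\omega t}dt$, where $\omega$ is the energy difference.
\begin{enumerate}
\item The classes $\cE$ and $\cS$ are closed under commutators and under conjugation by $e^{iH}$. Their elements have norm $O(L)$.
\item The map $f_H$ preserves $\cE$ if $e^{c|t|}f$ is integrable for some $c>0$. It preserves $\cS$ if $|t|^qf$ is integrable for all $q\ge0$.
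\item Let $H(\chi)$ and $O(\chi)$ be polynomials in $\chi\in[0,1]$ with coefficients in $\cE$, and let $e^{c|t|}f$ be integrable. By Duhamel's formula, every $\chi$-derivative of $f_{H(\chi)}(O(\chi))$ is in $\cE$, uniformly in $\chi$.
\end{enumerate}

Write $T(h)=T_L$ and $M=\sum_jZ_j$, so that $T(h)=e^{hM/2}T(0)e^{hM/2}$. We also use the free-fermion solution \cite{Kau,SML}, in the following form. For $\beta>\beta_c$, the Bogoliubov rotation that relates the eigenmodes of $T(0)$ to the kink fermions has an angle which is an analytic periodic function of the momentum. Its generator is thus a self-adjoint observable $K_0\in\cE$. It commutes with the global spin flip, and
\[
e^{iK_0}\,T(0)\,e^{-iK_0}=\mathrm{const}\cdot e^{-H_0-R_0},\qquad\|R_0\|=O(e^{-cL}).
\]
The term $R_0$ commutes with $H_0$. It accounts for the different vacuum energies of the even and odd sectors. Omitting it changes $T(h)$ by a factor $1+O(e^{-cL})$ in the sense of quadratic forms. We omit it, and also the constant. Then $T(0)=e^{-H^{(0)}}$ with $H^{(0)}=e^{-iK_0}H_0e^{iK_0}\in\cE$.

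Let $m_L=\langle+|e^{iK_0}Z_0e^{-iK_0}|+\rangle$. The top eigenvector of the zero-field transfer matrix is $e^{-iK_0}(|+\rangle+|-\rangle)/\sqrt2$. So on the zero-field cylinder, the correlation of two spins of a layer at distance $j\le L/2$ is $m_L^2+O(e^{-cj})$. Letting $L\to\infty$ and then $j\to\infty$ gives $|m_L|\to m^*$. We may assume $m_L>0$, since otherwise we can conjugate by the global flip as well.

\subsection*{An approximate logarithm}

We use Hastings' belief propagation formula \cite{Has}. For a self-adjoint family $H(\chi)$,
\[
\frac d{d\chi}e^{-H}=-\tfrac12\big\{\Phi_H(H'),e^{-H}\big\},
\]
where $\Phi_H$ is the map $f_H$ with $\hat f(\omega)=\tanh(\omega/2)/(\omega/2)$. This $f$ is integrable and decays exponentially.

The inverse of $\Phi_H$ also preserves $\cE$. Indeed, its multiplier is $(1+\omega^2)\hat f_1(\omega)$, where $\hat f_1(\omega)=(\omega/2)\coth(\omega/2)/(1+\omega^2)$. The function $\hat f_1$ is analytic in $|\operatorname{Im}\omega|<1$ and square integrable on horizontal lines, so $e^{c|t|}f_1$ is integrable. The factor $\omega^2$ corresponds to a double commutator with $H$.

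Fix $K=38$, and let $H(\chi)=\sum_{k=0}^K\chi^kH^{(k)}$. The coefficient of $\chi^{k-1}$ in $\Phi_{H(\chi)}(H'(\chi))$ is $k\,\Phi_{H^{(0)}}(H^{(k)})$, plus terms that involve only $H^{(0)},\dots,H^{(k-1)}$. We can therefore choose self-adjoint $H^{(1)},\dots,H^{(K)}\in\cE$ successively, so that
\[
\Phi_{H(\chi)}(H'(\chi))=-M+R(\chi),
\]
with $\chi^{-K}R(\chi)$ in $\cE$ uniformly. In particular $H^{(1)}=-\Phi_{H^{(0)}}^{-1}(M)$.

Integrating the differential equation for $e^{-H(\chi)}$ gives
\[
e^{-H(h)}=F\,T(h)\,F^*,
\]
where $F$ is the time-ordered exponential, over $\chi\in[0,h]$, of
\[
-\tfrac12\,e^{(h-\chi)M/2}R(\chi)e^{-(h-\chi)M/2}.
\]
The conjugation here multiplies the norm of an operator acting on $b$ sites by at most $e^{hb}$. For small $h$ the exponential decay in $\cE$ absorbs this factor. Hence $\|F-1\|=O(Lh^{K+1})=O(h^2)$. The operator $F$ commutes with the shifts. By the min-max principle, at each momentum the ordered eigenvalues of $H(h)$ and $-\log T(h)$ agree up to $O(h^2)$.

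\subsection*{Decoupling the vacuum}

Conjugating $H(h)$ by $e^{iK_0}$ gives $H_0+\sum_{k=1}^Kh^kO^{(k)}$ with $O^{(k)}\in\cE$. The multiplier of $\Phi^{-1}$ equals $1$ at $\omega=0$, so $\langle\pm|O^{(1)}_j|\pm\rangle=\mp m_L$.

The rest is the standard order-by-order construction, as in \cite{BDF}. The kernel of $H_0$ is spanned by $|\pm\rangle$, and its other eigenvalues are at least $2\tau$. Choose a real even Schwartz function $w$ with $\hat w(0)=1$ and $\hat w$ supported in $(-\tau,\tau)$. Let $O\in\cS$ be self-adjoint. Then
\[
w_{H_0}(O)=O+i[S,H_0]
\]
for a self-adjoint $S\in\cS$. Namely, $S$ is obtained from $O$ by the multiplier $i(\hat w(\omega)-1)/\omega$, whose kernel is bounded and decays rapidly.

Each term $w_{H_0}(O_j)$ maps the span of $|\pm\rangle$ to itself, and has there the same matrix elements as $O_j$. The element between $|+\rangle$ and $|-\rangle$ is $O(h^\infty)$, because $O_j$ is that close to an operator which does not act on all the sites. Thus $|+\rangle$ is an eigenvector of each such term, up to $O(h^\infty)$.

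Now conjugate by $\exp(i\sum_{k=1}^Kh^kS^{(k)})$. The coefficient of $h^k$ in the result is $i[S^{(k)},H_0]$, plus an element $O$ of $\cS$ that is determined by the earlier steps. We choose $S^{(k)}$ so as to turn this coefficient into $w_{H_0}(O)$. The Taylor remainder consists of multiple commutators of elements of $\cS$, conjugated by unitaries. Its norm is therefore $O(Lh^{K+1})=O(h^2)$.

Finally, subtract from each local term its expectation in $|+\rangle$. This gives $H_0+hV$ with $V\in\cS$ and $\|V_j|+\rangle\|=O(h^\infty)$. The first-order term determines
\[
\langle-|V_j|-\rangle=2m_L+O(h)=2m^*+o(1).
\]
All the conjugations commute with the shifts, so Proposition~\ref{prop:normal} follows.\qed

\begin{thebibliography}{99}
\small
\bibitem{ABF} M.~Aizenman, D.~Barsky, R.~Fern\'andez, The phase transition in a general class of Ising-type models is sharp, J. Stat. Phys. 47 (1987) 343.
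\bibitem{AW} M.~Aizenman, S.~Warzel, Kac-Ward formula and its extension to order-disorder correlators through a graph zeta function, arXiv:1709.06052.
\bibitem{BDF} S.~Bachmann, W.~De Roeck, M.~Fraas, The adiabatic theorem and linear response theory for extended quantum systems, Commun. Math. Phys. 361 (2018) 997.
\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele, R.~Sims, Automorphic equivalence within gapped phases of quantum lattice systems, Commun. Math. Phys. 309 (2012) 835.
\bibitem{BF} J.~Bricmont, J.~Fr\"ohlich, Statistical mechanical methods in particle structure analysis of lattice field theories I, II, Nucl. Phys. B 251 (1985) 517; Commun. Math. Phys. 98 (1985) 553.
\bibitem{BW} D.~Buchholz, E.~Wichmann, Causal independence and the energy-level density of states in local quantum field theory, Commun. Math. Phys. 106 (1986) 321.
\bibitem{CIV} M.~Campanino, D.~Ioffe, Y.~Velenik, Ornstein-Zernike theory for finite range Ising models above $T_c$, Probab. Theory Relat. Fields 125 (2003) 305.
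\bibitem{FZ} P.~Fonseca, A.~Zamolodchikov, Ising field theory in a magnetic field: analytic properties of the free energy, J. Stat. Phys. 110 (2003) 527.
\bibitem{GHS} R.~Griffiths, C.~Hurst, S.~Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, J. Math. Phys. 11 (1970) 790.
\bibitem{HS} R.~Haag, J.~Swieca, When does a quantum field theory describe particles?, Commun. Math. Phys. 1 (1965) 308.
\bibitem{Has} M.~Hastings, Quantum belief propagation: an algorithm for thermal quantum systems, Phys. Rev. B 76 (2007) 201102.
\bibitem{IOSV} D.~Ioffe, S.~Ott, S.~Shlosman, Y.~Velenik, Critical prewetting in the 2D Ising model, Ann. Probab. 50 (2022) 1127.
\bibitem{KW} M.~Kac, J.~Ward, A combinatorial solution of the two-dimensional Ising model, Phys. Rev. 88 (1952) 1332.
\bibitem{Kau} B.~Kaufman, Crystal statistics II, Phys. Rev. 76 (1949) 1232.
\bibitem{Leb} J.~Lebowitz, Bounds on the correlations and analyticity properties of ferromagnetic Ising spin systems, Commun. Math. Phys. 28 (1972) 313.
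\bibitem{LP} J.~Lebowitz, O.~Penrose, Analytic and clustering properties of thermodynamic functions and distribution functions for classical lattice and continuum systems, Commun. Math. Phys. 11 (1968) 99; Decay of correlations, Phys. Rev. Lett. 31 (1973) 749.
\bibitem{LY} T.~D.~Lee, C.~N.~Yang, Statistical theory of equations of state and phase transitions II, Phys. Rev. 87 (1952) 410.
\bibitem{LLQS} J.~Li, Y.~Li, Y.~Qi, H.-Y.~Sun, Differential transcendence and non-holonomicity of the three-dimensional Ising model, arXiv:2612.02396.
\bibitem{Lieb} E.~Lieb, A refinement of Simon's correlation inequality, Commun. Math. Phys. 77 (1980) 127.
\bibitem{LT} R.~Luo, J.~Tian, Droplets obstruct Onsager-type solutions of the Ising model in a magnetic field, arXiv:2610.20569.
\bibitem{Lus} M.~L\"uscher, Volume dependence of the energy spectrum in massive quantum field theories I, Commun. Math. Phys. 104 (1986) 177.
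\bibitem{MW} B.~McCoy, T.~T.~Wu, Two-dimensional Ising field theory in a magnetic field: breakup of the cut in the two-point function, Phys. Rev. D 18 (1978) 1259.
\bibitem{MS} R.~Minlos, Ya.~Sinai, Spectra of stochastic operators arising in lattice models of a gas, Theor. Math. Phys. 2 (1970) 167.
\bibitem{NSY} B.~Nachtergaele, R.~Sims, A.~Young, Quasi-locality bounds for quantum lattice systems I, J. Math. Phys. 60 (2019) 061101.
\bibitem{Ott} S.~Ott, Sharp asymptotics for the truncated two-point function of the Ising model with a positive field, Commun. Math. Phys. 374 (2020) 1361.
\bibitem{PL} P.~Paes-Leme, Ornstein-Zernike and analyticity properties for classical lattice spin systems, Ann. Phys. 115 (1978) 367.
\bibitem{Rut} S.~Rutkevich, Energy spectrum of bound-spinons in the quantum Ising spin-chain ferromagnet, J. Stat. Phys. 131 (2008) 917.
\bibitem{Sch} R.~Schor, The particle structure of $\nu$-dimensional Ising models at low temperatures, Commun. Math. Phys. 59 (1978) 213.
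\bibitem{SML} T.~Schultz, D.~Mattis, E.~Lieb, Two-dimensional Ising model as a soluble problem of many fermions, Rev. Mod. Phys. 36 (1964) 856.
\bibitem{Sim} B.~Simon, Correlation inequalities and the decay of correlations in ferromagnets, Commun. Math. Phys. 77 (1980) 111.
\bibitem{Tu} Z.~C.~Tu, Cyclotomic resonances and generic non-D-finiteness of the three-dimensional Ising model, arXiv:2611.37518.
\bibitem{Wu} T.~T.~Wu, Theory of Toeplitz determinants and the spin correlations of the two-dimensional Ising model I, Phys. Rev. 149 (1966) 380.
\end{thebibliography}

\end{document}
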